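# Regular boundary points and the optimal size of the singular set for elliptic systems with Hölder coefficients

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider solutions of $\operatorname{div}a(x,u,Du)=0$ and minimizers of convex integrals $\int F(x,u,Du)$ with $\alpha$-Hölder dependence on $(x,u)$. We prove that almost every boundary point of the Dirichlet problem is regular, for every $\alpha>0$ and in every dimension $n\ge3$. We also show that the interior singular set has dimension at most $n(n-2)/(n-2+2\alpha)$ for systems and $n(n-2)/(n-2+\alpha)$ for minimizers. Examples show that both interior bounds are optimal for every $\alpha\in(0,1)$.

## 1. Introduction

Let $n\ge3$, $p\ge2$, $0<\alpha\le1$ and $\omega(t)=\min\{1,t^\alpha\}$. Let $\Omega\subset\mathbb R^n$ be bounded and open. Assume that $a(x,u,z)\in\mathbb R^{N\times n}$ and $D_za$ are continuous on $\overline\Omega\times\mathbb R^N\times\mathbb R^{N\times n}$, and that
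$$
|a|+(1+|z|)|D_za|\le L(1+|z|)^{p-1},\qquad D_za\,\zeta\cdot\zeta\ge L^{-1}(1+|z|)^{p-2}|\zeta|^2. \tag{1.1}
$$
We consider $u\in W^{1,p}(\Omega;\mathbb R^N)$ in the two standard settings.

**(S)** The map $u$ is a weak solution of $\operatorname{div}a(x,u,Du)=0$, and
$$|a(x,v,z)-a(y,w,z)|\le L\,\omega(|x-y|+|v-w|)(1+|z|)^{p-1}.$$
In this case put $\sigma=\alpha$.

**(M)** The map $u$ minimizes $\int_\Omega F(x,u,Du)$ for its boundary values, $a=D_zF$, and
$$|F(x,v,z)-F(y,w,z)|\le L\,\omega(|x-y|+|v-w|)(1+|z|)^{p}.$$
In this case put $\sigma=\alpha/2$.

A point of $\overline\Omega$ is *regular* if $Du$ is Hölder continuous in a relative neighbourhood of it. The remaining points form the singular set $\Sigma$. We write $\dim$ for Hausdorff dimension.

### Previously known results

*Interior.* For (S), Mingione [12, 13] proved $\dim(\Sigma\cap\Omega)\le n-2\alpha$ if $a$ is independent of $u$ or if $n\le p+2$. Otherwise the known codimension is limited by the higher integrability exponent $p_1>p$ from Gehring's lemma.

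For (M), Kristensen and Mingione [10] proved the bound $n-\min\{\alpha,p_1-p\}$, and $n-\alpha$ in special cases. De Filippis, Kristensen, Mingione and Strong [5] recently extended dimension reduction to quasiconvex integrands, with codimension at most $\min\{\alpha,p_1-p\}$.

*Boundary.* Boundary singularities can occur even for smooth data [7]. For (S), Duzaar, Kristensen and Mingione [6] proved that almost every boundary point is regular if $\alpha>1/2$ and either $a$ is independent of $u$ or $n\le p+2$. For $p=2$ they reach $\alpha>1/2-\varepsilon$, with a small $\varepsilon$ coming from Gehring's lemma.

Later work treats minimizers under further structural assumptions [11], natural growth for $n\le4$ and $\alpha\ge1/2$ [2], and radial integrands of $(p,q)$-growth for $\alpha>1/2$ [9]. All these arguments show that the whole singular set is $\mathcal H^{n-1}$-negligible.

Beck [2, §6.3] records two open questions. Do regular boundary points exist for small $\alpha$? Can the dimension bounds be improved, and is their dependence on $\alpha$ genuine? We answer both for (S) and (M).

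### New results

**Theorem A.** Assume (1.1) and either (S) or (M).

1. In the interior,
$$\dim(\Sigma\cap\Omega)\le\frac{n(n-2)}{n-2+2\sigma}.$$
2. Suppose that $\partial\Omega$ is $C^{1,\alpha}$ and that $u$ has the boundary values of a map in $C^{1,\alpha}(\overline\Omega)$. Then
$$\dim(\Sigma\cap\partial\Omega)\le\max\Big\{n-2,\ \frac{(n-1)(n-2)}{n-2+2\sigma}\Big\}<n-1.$$
In particular, $\mathcal H^{n-1}$-almost every boundary point is regular.
3. The points $x\in\Sigma\cap\Omega$ with $\limsup_{r\to0}r^{-n}\int_{B_r(x)}|Du|^p<\infty$ form a set of dimension at most $n-2$, whatever the value of $\alpha$.

**Theorem B.** Let $n\ge3$, $p=2$ and $0<\alpha<1$. In each of the settings (S) and (M), and for each
$$0<d<\frac{n(n-2)}{n-2+2\sigma},$$
there are $N$, $L$, coefficients independent of $u$, and a solution (respectively a minimizer) $u\in W^{1,2}_0(B_1;\mathbb R^N)$ with $\mathcal H^d(\Sigma\cap B_1)>0$.

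In case (S) the system has the form $\operatorname{div}DF(Du)=\operatorname{div}G$. Here $G\in C^{0,\alpha}$, and $F$ is smooth and uniformly convex with bounded Hessian.

The bound in A(1) is strictly smaller than $n-2\sigma$ when $\sigma<1$, so it is new even without dependence on $u$. If $\sigma<\frac{n-2}{2(n-1)}$, Theorem B gives singular sets of dimension greater than $n-1$. Hence A(2) cannot follow from any estimate for the dimension of the whole singular set. We do not claim that the numerical bound in A(2) is optimal.

### Method

Our argument resembles the scheme of Irving and Koch [9]. They iterate, up to the boundary, between Besov differentiability and integrability of
$$V(Du),\qquad V(z)=(1+|z|^2)^{(p-2)/4}z,$$
and feed the result into an $\varepsilon$-regularity criterion.

Our iteration differs in three ways:

- The Besov quantity is integrated over the set of interest, which may be the boundary itself.
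- It is measured in $L^q$ for an optimal $q\ge2$.
- It is restricted to shrinking neighbourhoods of the points where $Du$ has a given growth rate.

To make this possible, we use comparison with frozen systems in place of difference quotients of $u$, in the tradition of Campanato and [6, 10].

The examples use the null Lagrangian method of Šverák and Yan [14]. For a different construction from infinitely many localized profiles, for fully nonlinear equations, see Chu [4].

## 2. Comparison with frozen systems

Flattening the boundary, subtracting the boundary datum and rescaling preserve our hypotheses, with a new $L$. We may therefore work in $B_1\cap H$, where either $H=\mathbb R^n$, or $H=\{x_n>0\}$ and $u=0$ on $B_1\cap\partial H$. In Sections 2–4, $c$ and $C$ depend only on $n,N,p,L,\alpha$ unless stated otherwise.

For $x\in\overline H$ put $\Omega(x,r)=B_r(x)\cap H$. These sets are convex and contain a ball of radius $r/2$. After scaling, their Sobolev, Poincaré and extension constants are therefore uniform. Write $(f)_{x,r}$ for the mean over $\Omega(x,r)$, and $\|f\|_{s,A}=(|A|^{-1}\int_A|f|^s)^{1/s}$. Define
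$$
E(x,r)=\|V(Du)-(V(Du))_{x,r}\|_{2,\Omega(x,r)},\qquad M(x,r)=\big(1+\|V(Du)\|_{2,\Omega(x,r)}^2\big)^{1/2}.
$$
For $0<\tau<1$, the triangle and Poincaré inequalities give
$$
M(x,\tau r)\le M(x,r)+C_\tau E(x,r),\qquad |(u)_{x,\tau r}-(u)_{x,r}|\le C_\tau rM(x,r)^{2/p}. \tag{2.1}
$$

We use the following standard inequalities, in which $(x,u)$ is fixed and the last line refers to (M):
$$
\begin{gathered}
|V(z)-V(z')|^2\approx(1+|z|+|z'|)^{p-2}|z-z'|^2\approx(a(z)-a(z'))\cdot(z-z'),\\
|a(z)-a(z')|\le C(1+|z|+|z'|)^{p-2}|z-z'|,\\
F(z)-F(z')-a(z')\cdot(z-z')\approx|V(z)-V(z')|^2.
\end{gathered}\tag{2.2}
$$
Put $\Phi(\zeta)=|\zeta|^2+|\zeta|^p$. If $\lambda=1+|\xi|$, then $|V(\xi+\lambda\zeta)-V(\xi)|^2\approx\lambda^p\Phi(\zeta)$.

**Lemma 1.** Let $B$ be a ball and $O$ an open convex set. Let $h\ge0$, and let $w\in W^{1,p}(2B)$ vanish outside $O$. Suppose that for every ball $B_\rho\subset2B$,
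$$
\int_{B_{\rho/2}}\Phi(Dw)\le C_0\int_{B_\rho}\Big[\Phi\Big(\frac{w-w_*}{\rho}\Big)+h\Big], \tag{2.3}
$$
where $w_*$ is the mean of $w$ on $B_\rho$ if $B_\rho\subset O$, and $w_*=0$ otherwise. Then there are $s_0>1$ and $C$, depending also on $C_0$, such that for $1<s\le s_0$,
$$\|\Phi(Dw)\|_{s,B}\le C\|\Phi(Dw)\|_{1,2B}+C\|h\|_{s,2B}.$$

*Proof.* If $B_\rho\not\subset O$, then by convexity $w$ vanishes on a fixed fraction of $B_{2\rho}$. In either case, the Sobolev–Poincaré inequalities for the exponents $2$ and $p$ give
$$\|\Phi(Dw)\|_{1,B_{\rho/2}}\le C\|\Phi(Dw)\|_{\frac n{n+2},B_{2\rho}}+C\|h\|_{1,B_{2\rho}}$$
whenever $B_{2\rho}\subset2B$. Gehring's lemma [8, Theorem 6.6] turns this reverse Hölder inequality into the conclusion. ∎

In the next lemma, the unknown Gehring exponent affects only the coefficient of $E$ in (2.5). That term will later be absorbed.

**Lemma 2.** Let $x\in\overline H$ and $B_R(x)\subset B_1$. Write $\Omega_r=\Omega(x,r)$, $E=E(x,R)$ and $M=M(x,R)$, and assume
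$$\delta:=RM^{2/p}\le1.$$
Put $u_0=(u)_{x,R}$ and $a_0=a(x,u_0,\cdot)$. Let $v\in u+W^{1,p}_0(\Omega_{R/4})$ solve $\operatorname{div}a_0(Dv)=0$. Then there is a matrix $\xi$ with $|\xi|\le M^{2/p}$ such that
$$\|V(Du)-V(\xi)\|_{2,\Omega_R}\le CE, \tag{2.4}$$
$$\|V(Du)-V(Dv)\|_{2,\Omega_{R/4}}\le C(\delta^\theta E+\delta^\sigma M), \tag{2.5}$$
$$R\,\|D[V(Dv)]\|_{2,\Omega_{R/8}}\le C(E+\delta^\sigma M). \tag{2.6}$$
Here $\theta>0$ depends only on the data. If $B_{R/2}(x)$ meets $\partial H$, then $\xi y=0$ for $y\in\partial H$.

*Proof.* **Step 1: choice of $\xi$.** Define $\xi_0$ by $V(\xi_0)=(V(Du))_{x,R}$. Then $|\xi_0|\le M^{2/p}$. If $B_{R/2}(x)$ misses $\partial H$, take $\xi=\xi_0$.

Otherwise, obtain $\xi$ from $\xi_0$ by setting the first $n-1$ columns to zero. The set $\Omega_R$ contains a half-ball of radius $R/2$, on whose flat face $u-\xi_0y=(\xi-\xi_0)y$. The trace and Poincaré inequalities give
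$$|\xi-\xi_0|\le C\|Du-\xi_0\|_{1,\Omega_R}.$$
Jensen's inequality for $\Phi$ yields $|V(\xi)-V(\xi_0)|\le CE$. This proves (2.4).

Set $\lambda=1+|\xi|$, so that $\lambda^p\le CM^2$ and $\lambda R\le2\delta$. Define
$$w=\frac{u-\xi y}{\lambda},\qquad \varpi=\omega(\delta+|u-u_0|),\qquad h=\begin{cases}\varpi^2&\text{in case (S)},\\ \varpi&\text{in case (M)}.\end{cases}$$
Extend $w$ and $h$ by zero to $B_{R/2}(x)\setminus H$. For $1\le s\le n/(n-1)$, the Sobolev–Poincaré inequality gives $\|u-u_0\|_{2s,\Omega_R}\le C\delta$. Hence
$$0\le h\le1,\qquad \|h\|_{s,\Omega_R}\le C\delta^{2\sigma}. \tag{2.7}$$

**Step 2: inequality (2.3) holds in $B_{R/2}(x)$ with $O=H$.**

In case (S), put
$$b(y,\zeta)=\lambda^{1-p}[a(y,u(y),\xi+\lambda\zeta)-a(y,u(y),\xi)].$$
By (2.2),
$$b\cdot\zeta\ge c\,\Phi(\zeta),\qquad |b|\le C(|\zeta|+|\zeta|^{p-1}). \tag{2.8}$$
The system reads $\operatorname{div}b(y,Dw)=\operatorname{div}g$, where $g=\lambda^{1-p}[a_0(\xi)-a(y,u,\xi)]$ satisfies $|g|\le C\varpi$. Test with $\eta^p(w-w_*)$, where $\eta$ is a cutoff between $B_{\rho/2}$ and $B_\rho$. Young's inequality gives (2.3).

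In case (M), put $F_0=F(x,u_0,\cdot)$ and
$$T(y,\tilde u,\zeta)=\lambda^{-p}[F(y,\tilde u,\xi+\lambda\zeta)-F_0(\xi)-\lambda a_0(\xi)\cdot\zeta].$$
With $\tilde\omega=\omega(|y-x|+|\tilde u-u_0|)$, we claim that
$$c\,\Phi(\zeta)-C\tilde\omega\le T\le C\Phi(\zeta)+C\tilde\omega. \tag{2.9}$$
Replacing $F$ by $F_0$ changes $T$ by at most $C\tilde\omega(1+|\zeta|^p)$. By (2.2), this proves the upper bound, and also the lower bound for bounded $\zeta$. Applying (2.2) to $F(y,\tilde u,\cdot)$ gives $T\ge c\Phi(\zeta)-C(1+|\zeta|)$, which proves the lower bound for large $\zeta$.

Let $\rho/2\le\rho_1<\rho_2\le\rho$, and let $\eta$ be a cutoff between $B_{\rho_1}$ and $B_{\rho_2}$. Compare $u$ with $\tilde u=u-\lambda\eta(w-w_*)$. The affine terms in $T$ do not affect minimality. Since $\lambda\rho\le2\delta$ and $\delta^\alpha\le\varpi$, this competitor satisfies
$$\tilde\omega\le3\varpi+2\Phi\big((w-w_*)/\rho\big).$$
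Thus (2.9) gives
$$
\int_{B_{\rho_1}}\Phi(Dw)\le C\int_{B_{\rho_2}\setminus B_{\rho_1}}\Phi(Dw)+C\Big(\frac{\rho}{\rho_2-\rho_1}\Big)^p\int_{B_\rho}\Big[\Phi\Big(\frac{w-w_*}\rho\Big)+h\Big].
$$
Hole filling and the usual iteration [8, Lemma 6.1] give (2.3).

In both cases, Lemma 1 now gives, for a fixed $s>1$ close to $1$,
$$\|\Phi(Dw)\|_{s,\Omega_{R/4}}\le C(\lambda^{-p}E^2+\delta^{2\sigma}). \tag{2.10}$$

**Step 3: proof of (2.5).** All norms and integrals in this step are over $\Omega_{R/4}$.

In case (S), test both systems with $u-v$. This gives
$$\int|V(Du)-V(Dv)|^2\le C\int\varpi\,(1+|Du|)^{p/2}\,|V(Du)-V(Dv)|.$$
Consequently,
$$\|V(Du)-V(Dv)\|_2^2\le C\lambda^p\|h(1+\Phi(Dw))\|_1\le C\lambda^p\big(\|h\|_1+\|h\|_1^{1/s'}\|\Phi(Dw)\|_s\big),$$
where $s'=s/(s-1)$ and we used $h\le1$. By (2.7) and (2.10), we obtain (2.5) with $\theta=\sigma/s'$.

In case (M), put $\psi=(v-u)/\lambda$, extended by zero. Then $\operatorname{div}b_0(Dw+D\psi)=0$, where $b_0(\zeta)=\lambda^{1-p}[a_0(\xi+\lambda\zeta)-a_0(\xi)]$ satisfies (2.8). In particular,
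$$b_0(Dw+D\psi)\cdot D\psi\ge c\,\Phi(D\psi)-C\Phi(Dw).$$
Testing with $\psi$ gives $\|\Phi(D\psi)\|_1\le C\|\Phi(Dw)\|_1$. Hence $\|v-u\|_p\le CRE^{2/p}\le C\delta$.

Testing with $\eta^p(\psi-\psi_*)$ gives (2.3) for $\psi$, with $O=\Omega_{R/4}$ and with $\Phi(Dw)1_O$ in place of $h$. After decreasing $s$ if necessary, Lemma 1 yields $\|\Phi(D\psi)\|_s\le C\|\Phi(Dw)\|_s$.

Let $\tilde h=\omega(\delta+|u-u_0|+|v-u|)$. Then $\tilde h\le1$ and $\|\tilde h\|_1\le C\delta^{2\sigma}$. By (2.2), the equation for $v$ and the minimality of $u$,
$$
\begin{aligned}
c\int|V(Du)-V(Dv)|^2&\le\int[F_0(Du)-F_0(Dv)]\\
&\le\int[F_0(Du)-F(y,u,Du)]+\int[F(y,v,Dv)-F_0(Dv)]\\
&\le C\lambda^p\int\tilde h\,\big(1+\Phi(Dw)+\Phi(D\psi)\big).
\end{aligned}
$$
Hölder's inequality gives (2.5) as before.

**Step 4: proof of (2.6).** Let $\Delta_t$ be the difference quotient in a direction $e_i$, with $i<n$ if $B_{R/2}(x)$ meets $\partial H$. Let $\eta$ be a cutoff between $B_{R/8}(x)$ and $B_{R/4}(x)$. Test the frozen system with $\Delta_{-t}(\eta^2\Delta_t(v-\xi y))$, use (2.2), and let $t\to0$. This gives
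$$
\begin{aligned}
\int\eta^2|D_i[V(Dv)]|^2&\le C\int|D\eta|^2(1+|Dv|)^{p-2}|Dv-\xi|^2\\
&\le CR^{-2}\int_{\Omega_{R/4}}|V(Dv)-V(\xi)|^2.
\end{aligned}
$$
With interior cutoffs the computation works in every direction. So $v\in W^{2,2}_{\rm loc}$, and the system holds almost everywhere in nondivergence form. By (1.1) it can be solved for $D_{nn}v$, giving $|D_{nn}v|\le C\sum_{i<n}|D_iDv|$.

Since $|D_i[V(Dv)]|\approx(1+|Dv|)^{(p-2)/2}|D_iDv|$, the displayed bound also holds for $i=n$. Now apply (2.4) and (2.5). ∎

## 3. The regularity criterion

The following criterion is classical; see [2, 8] and the references there. We include a proof under exactly our hypotheses.

**Lemma 3.** For every $K$ there is $\varepsilon_0>0$, depending also on the coefficients, with the following property. If $x\in\overline H\cap B_{1/2}$ and, for some $R$,
$$M(x,R)+|(u)_{x,R}|\le K,\qquad E(x,R)+R\le\varepsilon_0,$$
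then $x$ is regular.

*Proof.* We first show that there is $C_*$, independent of $K$ and of $\tau\in(0,1/16)$, such that
$$E(x,\tau R)\le C_*\tau E(x,R)+R^{\sigma/2} \tag{3.1}$$
whenever $x\in\overline H\cap B_{3/4}$, $M(x,R)+|(u)_{x,R}|\le K$ and $E(x,R)+R\le\varepsilon(K,\tau)$.

Suppose (3.1) fails along $(x_j,R_j)$, where $R_j\to0$ and $E_j=E(x_j,R_j)\to0$. Then $R_j^{\sigma/2}\le C_\tau E_j$, so $R_j^\sigma=o(E_j)$. Take $v_j$ and $\xi_j$ from Lemma 2. The right side of (2.5) is $o(E_j)$.

On $O_j=\{y\in B_{1/8}:x_j+R_jy\in H\}$ define
$$
w_j(y)=\frac{v_j(x_j+R_jy)-R_j\xi_jy-c_j}{R_jE_j},\qquad Y_j=\frac{V(\xi_j+E_jDw_j)-V(\xi_j)}{E_j},
$$
where $c_j$ makes the mean of $w_j$ zero. The map $w_j$ is constant on the flat part of $\partial O_j$. By (2.4)–(2.6), for large $j$,
$$\|Y_j\|_{W^{1,2}(O_j)}+\|w_j\|_{W^{2,2}(O_j)}\le C,$$
with $C$ independent of $K$ and $\tau$.

Extend both maps to $B_{1/8}$ with bounded norms. Along a subsequence:

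- $O_j\to O=B_{1/8}\cap\{y_n>-t\}$ for some $t\in[0,\infty]$;
- $\xi_j\to\xi$, and $x_j$ and $(u)_{x_j,R_j}$ converge;
- $w_j\rightharpoonup w$ in $W^{2,2}$, while $Dw_j\to Dw$ and $Y_j\to Y$ in $L^2$ and almost everywhere.

Then $Y=DV(\xi)Dw$ in $O$, and $w$ is constant on the flat part of $\partial O$.

Divide the nondivergence form of the frozen system by $(1+|Dv_j|)^{p-2}$. The resulting coefficients are bounded and converge almost everywhere to a constant tensor $A$ with ellipticity bounds $L^{-1}$ and $L$. Hence $\operatorname{div}(A\,Dw)=0$ in $O$.

The interior and flat-boundary estimates for constant coefficients [8, Chapter 10] give
$$\sup_{O\cap B_{1/16}}|D^2w|\le C\|Dw\|_{2,O}.$$
The linear map $DV(\xi)$ has condition number at most $p/2$, so $|DY|\le C$ on $O\cap B_{1/16}$. It follows that $\limsup_jE(x_j,\tau R_j)/E_j\le C\tau$. This is a contradiction if $C_*>C$, and (3.1) is proved.

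Now fix $\tau$ with $C_*\tau\le1/2$, and use (3.1) with $K+2$ in place of $K$. As long as it applies, $E(x,\tau^kR)$ is bounded by a geometrically decaying sequence, and the sum of these excesses is at most $2E(x,R)+C_\tau R^{\sigma/2}$. If $\varepsilon_0$ is small, (2.1) shows by induction that (3.1) applies for all $k$.

By continuity, the same argument works uniformly for all centres near $x$. Campanato's criterion shows that $V(Du)$, and hence $Du$, is Hölder continuous near $x$. ∎

## 4. Proof of Theorem A

Let either $S=\overline H$ and $d=n$, or $S=\partial H$ and $d=n-1$. Let $\mu$ be the restriction of $\mathcal H^d$ to $S$. Fix $q\ge2$ such that
$$\kappa:=\frac dq-\frac{n-2}2>0.$$
Note that $\kappa\le1$. Let $0\le t<1$, and let $Z\subset S\cap B_{1/2}$ be any set on which
$$M(z,r)^{2/p}\le Kr^{-t}\qquad(z\in Z,\ 0<r\le1/4). \tag{4.1}$$
For small $r$ put
$$
Z_r=\{x\in S:\operatorname{dist}(x,Z)<r/2\},
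$$
$$
\mathcal E(r)=\|E(\cdot,r)\|_{L^q(Z_r,\mu)},\qquad \mathcal M(r)=\|M(\cdot,r)\|_{L^q(Z_r,\mu)}.
$$
These norms are not averaged, and they are finite for each $r$. A bound $\mathcal E(r)\lesssim r^\beta$ is a localized $B^\beta_{q,\infty}$ estimate for $V(Du)$ on $S$.

**Proposition 4.** Let $0<\tau\le1/16$. For all sufficiently small $r$,
$$\mathcal E(\tau r)\le\big(C\tau^\kappa+C'r^{\theta(1-t)}\big)\mathcal E(r)+C'r^{\sigma(1-t)}\mathcal M(r), \tag{4.2}$$
$$\mathcal M(\tau r)\le\mathcal M(r)+C'\mathcal E(r). \tag{4.3}$$
Here $C'$ may depend on $\tau$ and $K$, but $C$ does not. Consequently, for every $0<\beta<\min\{\kappa,\sigma(1-t)\}$ there is a sequence $r_j=\tau^jr_0$ with
$$\sup_j r_j^{-\beta}\mathcal E(r_j)<\infty. \tag{4.4}$$

*Proof.* Inequality (4.3) follows from (2.1) and $Z_{\tau r}\subset Z_r$.

Let $x\in Z_r$. Then $\Omega(x,r)\subset\Omega(z,2r)$ for some $z\in Z$, so
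$$\delta=rM(x,r)^{2/p}\le CKr^{1-t}.$$
For small $r$, Lemma 2 applies with $R=r$. Let $v$ be the frozen solution. For $y\in S\cap B_{r/16}(x)$ put
$$I(y)=\int_{\Omega(y,\tau r)}|D[V(Dv)]|^2,\qquad I=\int_{\Omega(x,r/8)}|D[V(Dv)]|^2.$$
We have $I(y)\le I$, and Fubini's theorem gives $\int I(y)\,d\mu(y)\le C(\tau r)^dI$. Since $q\ge2$,
$$r^{-d}\int_{B_{r/16}(x)}I(y)^{q/2}\,d\mu(y)\le C\tau^dI^{q/2}.$$
Poincaré's inequality gives
$$E(y,\tau r)\le C(\tau r)^{1-n/2}I(y)^{1/2}+C\tau^{-n/2}\|V(Du)-V(Dv)\|_{2,\Omega(x,r/4)}.$$
Combining these estimates with (2.5) and (2.6), we obtain
$$
\begin{aligned}
\Big(r^{-d}\int_{B_{r/16}(x)}E(y,\tau r)^q\,d\mu(y)\Big)^{1/q}
&\le\big(C\tau^\kappa+C'r^{\theta(1-t)}\big)E(x,r)\\
&\quad+C'r^{\sigma(1-t)}M(x,r).
\end{aligned}
$$
Take the $L^q(Z_r,\mu)$ norm in $x$. For $y\in Z_{\tau r}$, the set $S\cap B_{r/16}(y)$ lies in $Z_r$ and has measure at least $cr^d$. Fubini's theorem therefore gives (4.2).

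To prove (4.4), choose $\tau$ with $C\tau^\kappa\le\tau^\beta/4$. Then choose a small $r_0$ with $C'r_0^{\theta(1-t)}\le\tau^\beta/4$. Writing $\mathcal E_j=\mathcal E(r_j)$ and $\mathcal M_j=\mathcal M(r_j)$, we have
$$\mathcal E_{j+1}\le\tfrac12\tau^\beta\mathcal E_j+C'r_j^\beta\mathcal M_j,\qquad \mathcal M_{j+1}\le\mathcal M_j+C'\mathcal E_j.$$
The quantity $\Theta_j=\mathcal M_j+2C'\mathcal E_j$ satisfies $\Theta_{j+1}\le(1+2C'^2r_j^\beta)\Theta_j$. Since $\sum r_j^\beta<\infty$, it is bounded. Thus $\mathcal M_j$ is bounded, and the first recurrence gives (4.4). ∎

**Lemma 5.** If (4.4) holds for some $\beta$, then for every $\eta\in\mathbb R$,
$$\dim\Big\{z\in Z:\limsup_{r\to0}r^\eta E(z,r)>0\Big\}\le\max\{0,\ d-q(\beta+\eta)\}.$$

*Proof.* Fix $\varepsilon>0$. Constants in this proof are independent of $j$. Let $A_j$ be the set of $z\in Z$ with $E(z,r)>\varepsilon r^{-\eta}$ for some $r\in(r_{j+1}/2,r_j/2]$.

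For such $z$ and every $x\in S\cap B_{r_j/2}(z)$, we have $x\in Z_{r_j}$ and $\Omega(z,r)\subset\Omega(x,r_j)$. Hence $E(x,r_j)\ge cr_j^{-\eta}$.

By (4.4), an $r_j$-separated subset of $A_j$ has at most $Cr_j^{-d+q(\beta+\eta)}$ points. So $A_j$ is covered by that many balls of radius $r_j$. Summing over $j$ gives the stated bound for $\dim(\limsup_jA_j)$. Finally take the union over $\varepsilon=1/k$, $k\in\mathbb N$. ∎

### Parts (1) and (2)

Choose
$$\kappa=\min\Big\{\sigma,\frac{d-n+2}2\Big\},\qquad q=\frac{2d}{n-2+2\kappa}\ge2.$$
Then
$$\Delta:=d-q\kappa=\max\Big\{n-2,\ \frac{d(n-2)}{n-2+2\sigma}\Big\}.$$
This is the bound in (1) when $d=n$, and the bound in (2) when $d=n-1$. It suffices to prove $\dim(\Sigma\cap S\cap B_{1/2})\le\Delta$.

For $z\in S\cap B_{1/2}$ define the growth exponent
$$\mathfrak t(z)=\inf\Big\{t\ge0:\sup_{r\le1/4}r^tM(z,r)^{2/p}<\infty\Big\}.$$
If $t<1$, the set $\{\mathfrak t<t\}$ is covered by countably many sets satisfying (4.1). Proposition 4 applies to each of them for every $\beta<\kappa(1-t)$. By Lemma 5,
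$$
\dim\Big\{z:\mathfrak t(z)<t,\ \limsup_{r\to0}r^\eta E(z,r)>0\Big\}\le\Delta+q(t-\eta)\qquad(\eta<t). \tag{4.5}
$$
We distinguish three classes of points.

*Points with $\mathfrak t(z)\ge1$.* Since $p\ge2$, for each $t<1$ we have
$$\limsup_{r\to0}r^{2t-n}\int_{\Omega(z,r)}(1+|Du|^p)=\infty.$$
By Vitali's covering lemma, these points form an $\mathcal H^{n-2t}$-null set. Their dimension is therefore at most $n-2\le\Delta$.

*Points with $0<\mathfrak t(z)<1$.* Suppose $0<\eta<\mathfrak t(z)<t<1$. If $E(z,r)=O(r^{-\eta})$, summing (2.1) over dyadic radii gives $M(z,r)^{2/p}\le M(z,r)=O(r^{-\eta})$. This contradicts $\eta<\mathfrak t(z)$. Thus $z$ belongs to the set in (4.5).

Cover $(0,1)$ by countably many such intervals $(\eta,t)$ of length at most $\varepsilon$. This class then has dimension at most $\Delta+q\varepsilon$, for every $\varepsilon>0$.

*Points with $\mathfrak t(z)=0$.* Apply (4.5) with $\eta=-t$. Outside a set of dimension at most $\Delta+2qt$, we have $E(z,r)=o(r^t)$. At such points, (2.1) shows that $M(z,r)$ and $(u)_{z,r}$ stay bounded. They are regular by Lemma 3. Letting $t\to0$ completes the proof.

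### Part (3)

Take $S=H=\mathbb R^n$, $q=2$, $\kappa=1$ and $t=0$. By (2.1), it suffices to treat, for each $K$, the set
$$Z=\{z\in\Sigma\cap B_{1/2}:M(z,r)+|(u)_{z,r}|\le K\text{ for all }r\le1/4\}.$$
By Lemma 3, $E(z,r)\ge\varepsilon_0/2$ for all $z\in Z$ and all small $r$.

If $x\in Z_r$, then $\Omega(z,r/2)\subset\Omega(x,r)\subset\Omega(z,2r)$ for some $z\in Z$. Hence $\mathcal M(r)\le CK\varepsilon_0^{-1}\mathcal E(r)$. Inequality (4.2) becomes
$$\mathcal E(\tau r)\le(C\tau+o(1))\,\mathcal E(r)\qquad(r\to0).$$
Thus (4.4) holds for every $\beta<1$. Lemma 5 with $\eta=0$ gives $\dim Z\le n-2$. ∎

## 5. Proof of Theorem B

Auxiliary notation in this section is independent of Sections 2–4.

On $n\times n$ matrices consider the bilinear and quadratic forms
$$Q(z,z')=\operatorname{tr}z\,\operatorname{tr}z'-\operatorname{tr}(zz'),\qquad Q(z)=Q(z,z).$$
For matrices consisting of several $n\times n$ blocks, let $Q$ denote the sum over the blocks. Its norm does not depend on the number of blocks. On each block, $DQ(z)=2((\operatorname{tr}z)I-z^T)$. Therefore
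$$\operatorname{div}DQ(Du)=0\quad\text{for every }u\in W^{1,2}_{\rm loc}. \tag{5.1}$$
Call a set $K$ of matrices *positive* if there is $c>0$ with
$$Q(z-z')\ge c|z-z'|^2\qquad(z,z'\in K).$$

### 5.1 An entire profile with almost critical decay

**Lemma 6.** Let $0<\gamma<(n-2)/2$ and $m\ge n$. There are a multiple $N_0$ of $n$, a matrix $P\ne0$ and a map $W\in C^1(\mathbb R^n;\mathbb R^{N_0})$, smooth away from $0$, such that:

- $W(x)-Px$ is positively homogeneous of degree $m+1$ near $0$;
- $W$ is positively homogeneous of degree $1-\gamma$ near infinity;
- the compact set $K=\overline{DW(\mathbb R^n)}$, which contains $0$ and $P$, is positive.

*Proof.* Choose an integer $k\ge m$ so large that
$$c_0:=(n+1)(n-2-2\gamma)-4m^2/k>0.$$
Let $\delta>0$ be small. Take a smooth function $\Gamma:\mathbb R\to[-m,\gamma]$ with $0\le\Gamma'\le\delta$, equal to $-m$ near $-\infty$ and to $\gamma$ near $+\infty$. Define
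$$f(s)=\exp\Big(-\int_0^s\Gamma\Big),\qquad b(s)=\delta\int_s^\infty f.$$
For $\vartheta\in S^{n-1}$, let $Y_a(\vartheta)$, $1\le a\le(n+1)^k$, be the components of $2^{-k/2}(1,\vartheta)^{\otimes k}$. Writing $x=e^s\vartheta$, define the blocks of $W$ by
$$W^0(x)=b(s)\,x,\qquad W^a(x)=f(s)Y_a(\vartheta)\,x\quad(a\ge1).$$
The first two assertions hold with $P=(b(-\infty)I,0,\dots,0)$. With $\nabla$ denoting the spherical gradient,
$$
DW^0=bI-\delta f\,\vartheta\otimes\vartheta,\qquad DW^a=f\big[Y_aI+\vartheta\otimes(\nabla Y_a-\Gamma Y_a\vartheta)\big]. \tag{5.2}
$$

Take a second point $\tilde x=e^{\tilde s}\tilde\vartheta$, and mark values there with a tilde. We may assume $\tilde f\le f$. Since $f$ is log-concave, it is at least $\tilde f$ between $s$ and $\tilde s$. Hence
$$|\Gamma-\tilde\Gamma|\,\tilde f\le\delta|s-\tilde s|\,\tilde f\le|b-\tilde b|. \tag{5.3}$$
Put
$$t=\vartheta\cdot\tilde\vartheta,\qquad y=1-t=\tfrac12|\vartheta-\tilde\vartheta|^2,\qquad g=\sum_aY_a\tilde Y_a=\Big(\frac{1+t}2\Big)^k.$$
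By (5.2) and (5.3),
$$|DW(x)-DW(\tilde x)|^2\le C\big[(b-\tilde b)^2+(f-\tilde f)^2+yf^2\big]. \tag{5.4}$$

Differentiating the identity for $g=g(t)$ along the sphere gives
$$\sum_a(\tilde\vartheta\cdot\nabla Y_a)\tilde Y_a=(1-t^2)g'=kyg,$$
$$\sum_a(\tilde\vartheta\cdot\nabla Y_a)(\vartheta\cdot\nabla\tilde Y_a)=(1-t^2)^2g''-t(1-t^2)g'=(k^2y^2-ky)g.$$
Moreover, $\operatorname{tr}DW^a=(n-\Gamma)fY_a$ and
$$
\operatorname{tr}\big(DW^a(x)DW^a(\tilde x)\big)=f\tilde f\Big[(n-\Gamma-\tilde\Gamma)Y_a\tilde Y_a+(\tilde\vartheta\cdot\nabla Y_a-t\Gamma Y_a)(\vartheta\cdot\nabla\tilde Y_a-t\tilde\Gamma\tilde Y_a)\Big].
$$
Therefore $\mathcal S(x,\tilde x):=\sum_{a\ge1}Q(DW^a(x),DW^a(\tilde x))$ equals
$$
f\tilde fg\Big[(n-1)(n-\Gamma-\tilde\Gamma)+y\big(k(1+\Gamma+\tilde\Gamma)+2\Gamma\tilde\Gamma\big)-y^2(k+\Gamma)(k+\tilde\Gamma)\Big].
$$
In particular, $\mathcal S(x,x)=(n-1)(n-2\Gamma)f^2$.

The term containing $y^2$ is nonpositive because $k\ge m$. Also $g(1+ky/2)\le1$, that is, $kyg\le2(1-g)$. With $B=1+2\gamma+2m^2/k$, it follows that
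$$\mathcal S(x,\tilde x)\le f\tilde f\big[g(n-1)(n-\Gamma-\tilde\Gamma)+2B(1-g)\big].$$
Put
$$Q_1:=\sum_{a\ge1}Q\big(DW^a(x)-DW^a(\tilde x)\big)=\mathcal S(x,x)+\mathcal S(\tilde x,\tilde x)-2\mathcal S(x,\tilde x).$$
Since $(n-1)(n-2\gamma)-2B=c_0$, we obtain
$$
Q_1\ge g(n-1)\big[(n-2\Gamma)(f-\tilde f)^2+2(\tilde\Gamma-\Gamma)\tilde f(f-\tilde f)\big]+c_0(1-g)(f^2+\tilde f^2).
$$
By (5.3) and $n-2\Gamma>2$, the square bracket is at least $(f-\tilde f)^2-(b-\tilde b)^2$. Also $1-g\ge y/2$. With $c_1=\min\{1,c_0/4\}$, which is independent of $\delta$, we conclude that
$$Q_1\ge c_1\big[(f-\tilde f)^2+yf^2\big]-(n-1)(b-\tilde b)^2. \tag{5.5}$$

For the remaining block,
$$
\begin{aligned}
Q\big(DW^0(x)-DW^0(\tilde x)\big)
&=n(n-1)(b-\tilde b)^2-2(n-1)\delta(b-\tilde b)(f-\tilde f)-2\delta^2f\tilde f(1-t^2)\\
&\ge(n-1)^2(b-\tilde b)^2-(n-1)\delta^2(f-\tilde f)^2-4\delta^2yf^2.
\end{aligned}
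$$
Add this to (5.5) and choose $\delta$ with $(n+3)\delta^2\le c_1/2$. Since $n\ge3$, the sum controls the right side of (5.4). Thus $K$ is positive. ∎

### 5.2 An unbounded chain of profiles

Let $N=JN_0$, and regard $\mathbb R^N$ as $J$ copies of $\mathbb R^{N_0}$. For $k\ge1$, let $\iota_k$ be the inclusion into the copy numbered $k$ modulo $J$. We use the same symbol for matrices. Put
$$A_1=0,\qquad A_{k+1}=A_k+\iota_kP,\qquad \mathcal K=\bigcup_{k\ge1}(A_k+\iota_kK).$$
Then $|A_k|\to\infty$ and $|A_k|\le k|P|$.

**Lemma 7.** If $J$ is large, there is $F_0\in C^{1,1}(\mathbb R^{N\times n})$ with $cI\le D^2F_0\le CI$ almost everywhere and $DF_0=DQ$ on $\mathcal K$.

*Proof.* We first show that $\mathcal K$ is positive. Let $z=A_k+\iota_k\zeta$ and $z'=A_l+\iota_l\zeta'$, with $\zeta,\zeta'\in K$ and $k\le l$. The case $k=l$ is Lemma 6.

If $0<l-k<J$, then
$$z'-z=\iota_k(P-\zeta)+\sum_{k<i<l}\iota_iP+\iota_l\zeta'.$$
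The terms lie in distinct copies, and each is a difference of two elements of $K$. Lemma 6 applies term by term.

If $l-k\ge J$, the component of $A_l-A_k$ in each copy is a positive integer multiple of $P$. Hence
$$Q(A_l-A_k)\ge c|A_l-A_k|^2,\qquad |A_l-A_k|\ge\sqrt J\,|P|,$$
with $c$ independent of $J$. The matrix $z'-z$ differs from $A_l-A_k$ by at most $2\max_K|\zeta|$. For large $J$ this gives $Q(z'-z)\ge\frac c2|z'-z|^2$. So $\mathcal K$ is positive.

We now use the extension theorem of Azagra and Mudarra [1]. Suppose a function $\phi$ and a vector field $G$ on a subset of a Hilbert space satisfy, for some $\Lambda>0$,
$$\phi(z')-\phi(z)-G(z)\cdot(z'-z)\ge\frac1{2\Lambda}|G(z')-G(z)|^2.$$
Then $\phi$ has a convex extension whose gradient is globally Lipschitz and extends $G$.

Let $c$ be the positivity constant of $\mathcal K$. Take $\phi=Q-\frac c2|\cdot|^2$ and $G=D\phi$ on $\mathcal K$. The left side above equals $\phi(z'-z)\ge\frac c2|z'-z|^2$, and $G$ is linear, so the theorem applies. Adding $\frac c2|z|^2$ to the extension gives $F_0$. ∎

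### 5.3 The map and its singular set

Choose $\gamma$ close to $(n-2)/2$ and $m$ large, so that
$$d<d_*:=\frac{n\gamma}{\gamma+\sigma}\cdot\frac{m-\sigma}m.$$
For small $r>0$ put
$$\rho=r^{\gamma/(\gamma+\sigma)},\qquad \ell=r^{m/(m-\sigma)}.$$
Then $2\ell<r<\rho$, and
$$(r/\rho)^\gamma=\rho^\sigma,\qquad (\ell/r)^m=\ell^\sigma,\qquad \rho^n=\ell^{d_*}. \tag{5.6}$$

Let $\chi$ be a smooth radial cutoff, equal to $1$ on $B_1$ and supported in $B_2$. Define
$$U_r(x)=\chi(x/\ell)\,Px+\big(\chi(x/\rho)-\chi(x/\ell)\big)\,rW(x/r).$$
This map is smooth. It equals $Px$ for $|x|\le\ell$, equals $rW(x/r)$ for $2\ell\le|x|\le\rho$, and vanishes for $|x|\ge2\rho$. Thus $DU_r\in K$ outside two annuli. On those annuli, Lemma 6 and (5.6) give
$$
\begin{aligned}
|DU_r-P|+\ell|D^2U_r|&\le C\ell^\sigma&&(\ell<|x|<2\ell),\\
|DU_r|+\rho|D^2U_r|&\le C\rho^\sigma&&(\rho<|x|<2\rho),
\end{aligned}\tag{5.7}
$$
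with $C$ independent of $r$.

We choose radii $r_k$ inductively, with corresponding $\rho_k$ and $\ell_k$. Start with $\mathcal C_0=\overline B_{1/2}$ and $\ell_0=1/2$. Suppose $\mathcal C_{k-1}$ is a finite union of disjoint closed balls of radius $\ell_{k-1}$. Inside each, place the same number
$$n_k\ge c(\ell_{k-1}/\rho_k)^n$$
of disjoint open balls of radius $3\rho_k$. Let $X_k$ be the set of all their centres, and put $\mathcal C_k=\bigcup_{x\in X_k}\overline B_{\ell_k}(x)$. By (5.6), we can choose $r_k$ so small that
$$\mu_k:=(n_1\cdots n_k)^{-1}\le C\ell_{k-1}^{-n}\ell_k^{d_*}\le\ell_k^d.$$

Let $\mathcal C=\bigcap_k\mathcal C_k$. Let $\mu$ be the probability measure on $\mathcal C$ giving mass $\mu_k$ to each ball of $\mathcal C_k$. Consider a ball of radius $t\in[\ell_k,\ell_{k-1})$, with $k\ge2$.

- If $t\le\rho_k$, it meets at most one ball of $\mathcal C_k$. Its mass is at most $\ell_k^d\le t^d$.
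- If $t>\rho_k$, it meets at most $C(t/\rho_k)^n$ such balls. Its mass is at most $C(t/\ell_{k-1})^n\mu_{k-1}\le Ct^d$.

The mass distribution principle gives $\mathcal H^d(\mathcal C)>0$.

Define
$$u=\sum_{k\ge1}\sum_{x\in X_k}\iota_kU_{r_k}(\,\cdot-x).$$
By induction, the sum of the first $k-1$ generations has gradient $A_k$ on $\mathcal C_{k-1}$. The $k$th generation has uniformly bounded gradient and is supported in $\mathcal C_{k-1}$. Since $|\mathcal C_k|\le3^{-nk}|\mathcal C_0|$, the series converges in $W^{1,2}_0(B_1)$ and $|\mathcal C|=0$.

The map $u$ is smooth outside $\mathcal C$. On $\mathcal C_{k-1}\setminus\mathcal C_k$ we have $|Du-A_k|\le C$. Since $\mathcal C$ lies in the interior of every $\mathcal C_k$,
$$|Du(x)|\to\infty\quad\text{as }\operatorname{dist}(x,\mathcal C)\to0,\ x\notin\mathcal C. \tag{5.8}$$
Thus the singular set of $u$ is exactly $\mathcal C$.

### 5.4 The coefficients

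Consider the transition annuli
$$T=\{y:t_T<|y-x|<2t_T\},\qquad x\in X_k,\quad t_T\in\{\ell_k,\rho_k\}.$$
They are pairwise disjoint. Outside these annuli and $\mathcal C$, we have $Du\in\mathcal K$. Put $A_T=A_{k+1}$ if $t_T=\ell_k$, and $A_T=A_k$ if $t_T=\rho_k$. By (5.7),
$$|Du-A_T|+t_T|D^2u|\le Ct_T^\sigma\quad\text{in }T. \tag{5.9}$$

Define $G_T=1_T\,(DF_0-DQ)(Du)$. The field $DF_0-DQ$ is Lipschitz and vanishes on $\mathcal K$. Also $A_T\in\mathcal K$, and $Du\in\mathcal K$ on $\partial T$. Hence
$$\|G_T\|_\infty\le Ct_T^\sigma,\qquad \operatorname{Lip}(G_T)\le Ct_T^{\sigma-1}, \tag{5.10}$$
and $DF_0(Du)-\sum_TG_T=DQ(Du)$ almost everywhere.

We next smooth $F_0$. Take a locally finite smooth partition of unity $(\zeta_j)$ on $\mathbb R^{N\times n}$ with compact supports. Let $F^{(j)}$ be the mollification of $F_0$ at scale $\varepsilon_j$, and set
$$e_j=F^{(j)}-F_0,\qquad F_1=\sum_j\zeta_jF^{(j)}=F_0+\sum_j\zeta_je_j.$$
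Then $F_1$ is smooth, and
$$D^2F_1=\sum_j\zeta_jD^2F^{(j)}+\sum_j\big(D\zeta_j\otimes De_j+De_j\otimes D\zeta_j+e_jD^2\zeta_j\big).$$
As $\varepsilon_j\to0$, we have $e_j\to0$ in $C^1_{\rm loc}$. For sufficiently small $\varepsilon_j$, it follows that $F_1$ is uniformly convex with bounded Hessian.

For fixed $j$, the field $D(\zeta_je_j)$ has support in a fixed compact set. As $\varepsilon_j\to0$, it tends uniformly to zero and its Lipschitz constant stays bounded. By (5.8), its composition with $Du$, set equal to zero on $\mathcal C$, vanishes in a fixed neighbourhood of $\mathcal C$.

Since $u$ is smooth away from $\mathcal C$, this composition also tends uniformly to zero with bounded Lipschitz constant. As $\alpha<1$, we can choose $\varepsilon_j$ so that its $C^{0,\alpha}$ norm is at most $2^{-j}$. Consequently,
$$G':=(DF_1-DF_0)(Du)\in C^{0,\alpha}(\overline B_1),$$
and
$$DF_1(Du)-G'-\sum_TG_T=DQ(Du)\quad\text{almost everywhere}. \tag{5.11}$$

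We use one elementary fact. If functions are nonzero on pairwise disjoint sets and each has $C^{0,\alpha}$ seminorm at most $C$, then their sum has seminorm at most $2C$.

**Case (S), $\sigma=\alpha$.** By (5.10), $G=G'+\sum_TG_T$ belongs to $C^{0,\alpha}$. The field $a(x,z)=DF_1(z)-G(x)$ satisfies (1.1) and the Hölder condition in (S), with $p=2$. By (5.11) and (5.1), $\operatorname{div}a(x,Du)=0$.

**Case (M), $\sigma=\alpha/2$.** Use the radial cutoff $\chi$ on matrices as well. For a large constant $\Lambda$ define
$$
F(x,z)=F_1(z)-G'(x)\cdot z-\sum_TR_T(x,z),
$$
$$
R_T(x,z)=G_T(x)\cdot(z-A_T)\,\chi\Big(\frac{z-A_T}{\Lambda t_T^\sigma}\Big).
$$
Each generation contains finitely many annuli, and $|A_k|\to\infty$. The sum is therefore locally finite in $(x,z)$, so $F$, $D_zF$ and $D_z^2F$ are continuous.

For each $x$, at most one $R_T(x,\cdot)$ is nonzero. By (5.10), $|D_zR_T|\le C$ and $|D_z^2R_T|\le C/\Lambda$. Hence $D_zF$ satisfies (1.1) with $p=2$ when $\Lambda$ is large.

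Uniformly in $z$, (5.10) also gives
$$|R_T|\le C\Lambda t_T^{\alpha},\qquad \operatorname{Lip}_x(R_T)\le C\Lambda t_T^{\alpha-1}.$$
Thus $F$ satisfies the Hölder condition in (M).

Finally, for large $\Lambda$, (5.9) shows that the cutoff in $R_T$ equals $1$ near $z=Du(x)$ whenever $x\in T$. Hence $D_zR_T(x,Du)=G_T$. By (5.11), $D_zF(x,Du)=DQ(Du)$ almost everywhere, and this field is divergence free by (5.1). Since $F$ is convex in $z$, the map $u$ is a minimizer.

In both cases $\Sigma=\mathcal C$ and $\mathcal H^d(\Sigma)>0$. ∎

## References

The perturbation method of Campanato mentioned in the introduction is presented in [3, 8].

1. D. Azagra, C. Mudarra, *An extension theorem for convex functions of class $C^{1,1}$ on Hilbert spaces*, J. Math. Anal. Appl. 446 (2017).
2. L. Beck, *Boundary regularity for elliptic systems under a natural growth condition*, Ann. Mat. Pura Appl. 190 (2011), 553–588; arXiv:1002.1935.
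3. M. Giaquinta, *Multiple Integrals in the Calculus of Variations and Nonlinear Elliptic Systems*, Princeton University Press, 1983.
4. B. Chu, *On singular sets of fully nonlinear uniformly elliptic equations*, arXiv:2608.18217.
5. C. De Filippis, J. Kristensen, G. Mingione, A. Strong, *The singular set of minima of multiple integrals*, arXiv:2609.11546.
6. F. Duzaar, J. Kristensen, G. Mingione, *The existence of regular boundary points for non-linear elliptic systems*, J. Reine Angew. Math. 602 (2007), 17–58.
7. M. Giaquinta, *A counter-example to the boundary regularity of solutions to elliptic quasilinear systems*, Manuscripta Math. 24 (1978).
8. E. Giusti, *Direct Methods in the Calculus of Variations*, World Scientific, 2003.
9. C. Irving, L. Koch, *Boundary regularity results for minimisers of convex functionals with $(p,q)$-growth*, arXiv preprint, December 2022.
10. J. Kristensen, G. Mingione, *The singular set of minima of integral functionals*, Arch. Ration. Mech. Anal. 180 (2006), 331–398.
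11. J. Kristensen, G. Mingione, *Boundary regularity in variational problems*, Arch. Ration. Mech. Anal. 198 (2010), 369–455.
12. G. Mingione, *The singular set of solutions to non-differentiable elliptic systems*, Arch. Ration. Mech. Anal. 166 (2003), 287–301.
13. G. Mingione, *Bounds for the singular set of solutions to non linear elliptic systems*, Calc. Var. Partial Differential Equations 18 (2003), 373–400.
14. V. Šverák, X. Yan, *Non-Lipschitz minimizers of smooth uniformly convex functionals*, Proc. Natl. Acad. Sci. USA 99 (2002), 15269–15276.
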